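\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,text={140mm,240mm},centering]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{IntroTheo}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\lr}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Hnr}{H^3_{\mathrm{nr}}}

\begin{document}

\title[Zero-cycles on intersections of two quadrics]{Zero-cycles on
intersections of two quadrics\\ over $p$-adic fields}
\author{Claude}
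\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that over every $p$-adic field there is a smooth intersection of two
quadrics in $\PP^5$ with two rational points which are not rationally
equivalent. This answers a question recorded by Colliot-Th\'el\`ene, both for
zero-cycles and for $R$-equivalence. For any such threefold with a rational
point the Chow group of zero-cycles of degree zero has order at most two, and
for odd $p$ we compute it from the reduction of the discriminant curve. The
construction also gives smooth Fano complete intersections, in every dimension
at least three, with zero-cycles that the Brauer group does not detect.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent For a proper variety $X$ over a field $K$ let $A_0(X)$ be the group of
zero-cycles of degree zero modulo rational equivalence. Let $X(K)/R$ be the set
of rational points modulo $R$-equivalence, the equivalence relation generated
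by lying in the image of $\PP^1(K)$ under a morphism $\PP^1_K\to X$. Points
which are $R$-equivalent are rationally equivalent.

Suppose that $K$ is a finite extension of $\Q_p$ and that $X\subset\PP^n_K$ is a
smooth complete intersection of two quadrics with a rational point. For $n=4$
both $A_0(X)$ and $X(K)/R$ can be non-trivial. For $n\ge7$ both are trivial, by
Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}. For $n=6$ and $p$
odd Parimala and Suresh \cite{PS1} proved $A_0(X)=0$. The case $n=5$ is listed
as open, for both invariants, in \cite[\S12.6.3]{CT}. Here the usual way of
separating points is not available, because every Brauer class on $X$ is
constant. Our main result is the following.

\begin{IntroTheo}
Let $K$ be a finite extension of $\Q_p$. If $X\subset\PP^5_K$ is a smooth
complete intersection of two quadrics with a rational point, then $A_0(X)$ is
$0$ or $\Z/2$. For every $K$ there is such an $X$ for which $A_0(X)=\Z/2$ is
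generated by the difference of two rational points. In particular $X(K)/R$ can
be non-trivial.
\end{IntroTheo}

Over $\Q_3$, for instance, one can take
\[
a_1^2+a_2^2+3b_1^2=xy,\qquad b_1^2+b_2^2+9(x+y)a_1=3xy ,
\]
with the two points where only $x$, respectively only $y$, is non-zero. For odd
$p$ we also give a finite test which decides the order of $A_0(X)$ for every $X$
(Theorem~\ref{Main2}). We do not prove such a test for $p=2$, and we prove no
upper bound for $X(K)/R$.

The non-vanishing is proved in Sections~2 and~3, which use only intersection
theory on arithmetic surfaces. We write down a $\Z/2$-valued function on closed
points and verify, one curve at a time, that it kills principal divisors. The
use of intersection numbers with vertical divisors to detect zero-cycles is well
known, see \cite{EW} and Bloch's appendix to it. Our examples are small
deformations of singular varieties of the kind that occurs in the descent on
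Ch\^atelet surfaces \cite{CSS}. The point is that the function survives the
deformation, although the Brauer class from which it comes does not.

Sections~4 to~6 treat an arbitrary $X$. They rest on the work of
Colliot-Th\'el\`ene and Skorobogatov on quadric bundles \cite{CS}. The method of
bounding $A_0(X)$ by the third unramified cohomology of a discriminant curve is
that of \cite{CS} and \cite{PS1}. The results are assembled in Section~7, with a
consequence over number fields. Section~8 compares them with the Brauer--Manin
pairing.

\section{Background Material}

\subsection{Notation}\mbox{}\\
Throughout, $K$ is a non-archimedean local field with ring of integers $\OO$,
normalized valuation $v$, uniformizer $\pi$ and residue field $k$. In
Sections~2 and~3 its characteristic is arbitrary. Elsewhere $K$ is a finite
extension of $\Q_p$. We write $H^i(-)$ for \'etale cohomology with coefficients
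in $\Z/2$, and $(g)\in H^1$ for the class of a unit $g$.

\subsection{Quadratic forms}\mbox{}\\
Let $F$ be a field of characteristic zero. The following facts are due to
Pfister, Arason, Merkurjev--Suslin and Rost, see \cite{EKM}.

\begin{prop}\label{Pfister}
Let $\varphi$ be the norm form of a quaternion algebra with class
$\alpha\in H^2(F)$.\\
(i) An element $g\in F^\times$ is a value of $\varphi$ if and only if
$\alpha\cup(g)=0$, and if and only if $\varphi\otimes\langle1,-g\rangle$ is
hyperbolic.\\
(ii) A $3$-fold Pfister form is determined by its symbol in $H^3(F)$.\\
(iii) An anisotropic $3$-fold Pfister form containing $\varphi$ is isometric to
$\varphi\otimes\langle1,-g\rangle$ for some $g\in F^\times$.
\end{prop}

Let $q$ be a non-degenerate form of rank $4$ over $F$ with determinant $d$, and
put $E=F(\sqrt d)$. A non-degenerate ternary subform of $q$ defines a conic,
hence a quaternion class $\alpha_0\in H^2(F)$. The form $q_E$ is similar to the
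norm form of $\alpha=(\alpha_0)_E$, so $\alpha$ does not depend on the subform.
We call it the Clifford class of $q$. Let $N_q(F)\subset F^\times$ be the
subgroup generated by the norms from the finite extensions over which $q$ is
isotropic.

\begin{prop}\label{RankFour}
(i) The form $q$ is isotropic if and only if $\alpha=0$.\\
(ii) $N_q(F)=\{f\in F^\times\mid \alpha\cup(f)=0\text{ in }H^3(E)\}$.\\
(iii) The square class of $d$ and the class $\alpha$ determine $q$ up to
similarity.
\end{prop}

For (i) and (ii) see \cite[\S2]{CS}, combined with
Proposition~\ref{Pfister}(i). For (iii) see \cite{Wa}. By (ii), the group
$N_q(F)$ contains all squares and all products of two non-zero values of $q$.

\subsection{Quadric bundles}\mbox{}\\
Let $F=K(t)$ and let $\mathcal{Q}\to\PP^1_K$ be a quadric surface bundle with
generic form $q$. We call it simple if, over the local ring at each closed point
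$P$, it is defined by a form
\begin{equation}\label{simple}
\langle u_1,u_2,u_3,u_4\varpi^{\delta}\rangle,\qquad \delta\in\{0,1\},
\end{equation}
where the $u_i$ are units and $\varpi$ is a uniformizer. Then $\mathcal{Q}$ is
smooth over $K$. Let $F^\times_{\mathrm{dn}}$ be the group of those
$f\in F^\times$ which, for every $P$, are the product of a unit at $P$ and an
element of $N_q(F)$.

\begin{prop}[Colliot-Th\'el\`ene--Skorobogatov {\cite[\S4]{CS}}]\label{CSk}
For a simple quadric surface bundle there is an isomorphism
$A_0(\mathcal{Q})\cong F^\times_{\mathrm{dn}}/K^\times N_q(F)$.
\end{prop}

\subsection{Curves over $p$-adic fields}\mbox{}\\
Let $C$ be a smooth projective geometrically connected curve over $K$, with
function field $E$ and Jacobian $J$. There is an exact localization sequence
\begin{equation}\label{loc}
\bigoplus_P H^1(K(P))\lr H^3(C)\lr H^3(E)\lr\bigoplus_P H^2(K(P)),
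\end{equation}
where $P$ runs over the closed points. Let $\Hnr(C)$ be the kernel of the last
map. By Poincar\'e duality and local Tate duality, the cup product
$H^i(C)\times H^{4-i}(C)\to H^4(C)=\Z/2$ is a perfect pairing of finite groups,
and Gysin maps are dual to restriction maps. Hence $\Hnr(C)$ is dual to the
group of completely split double coverings
\[
V=\ker\Big[H^1(C)\lr\prod_P H^1(K(P))\Big].
\]
Let $r$ be the dimension of the maximal split torus in the special fibre of the
N\'eron model of $J$.

\begin{prop}[S.~Saito {\cite[Chapter II]{Sa}}]\label{Saito}
The $\Z/2$-vector space $V$, and hence $\Hnr(C)$, has dimension $r$.
\end{prop}

The next two results, \cite{PS2} and \cite[Theorem 3.1]{CTPS}, are needed only
in Section~6.

\begin{prop}\label{Hasse}
Assume that $p$ is odd.\\
(i) Every element of $H^3(E)$ is a symbol.\\
(ii) A quadratic form of rank at least $3$ over $E$ is isotropic if it is
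isotropic over the completion of $E$ at every discrete valuation.
\end{prop}

\section{A Reciprocity Law}

\noindent Let $K'$ be the unramified quadratic extension of $K$, with ring of
integers $\OO[\theta]$ and residue field $k'$. For a pair $a=(a_1,a_2)$ put
\[
N(a)=N_{K'/K}(a_1\theta+a_2)\in\OO[a_1,a_2].
\]
An \emph{odd extension} of $K$ is a field $L\supset K$, not necessarily
algebraic, with a discrete valuation $w$ which restricts to a positive multiple
of $v$ and whose residue field $\kappa$ does not contain $k'$. The form $N$ is
then anisotropic over $\kappa$, so that
\begin{equation}\label{normval}
w(N(a))=2\min(w(a_1),w(a_2))\qquad(a\in L^2).
\end{equation}
A finite extension of $K$ is odd exactly when its residue degree is odd.

Let $X\subset\PP^n_K$ be a closed subscheme and let $x,y$ be two of the
homogeneous coordinates. In this section we make the following\\[2mm]
{\bf Assumption.} No point of $X$ with values in an odd extension satisfies
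$x=y=0$.

\begin{defi}
A basis $(\ell,\ell')$ of $Kx\oplus Ky$ is \emph{normic} for $X$ if the following
holds. For every odd extension $L$ and every point of $X(L)$ at which
$w(\ell)=w(\ell')$, the residue class of $\ell/\ell'$ is a value of $N$ over
$\kappa$.
\end{defi}

Let $(\ell_1,\ell_1')$ and $(\ell_2,\ell'_2)$ be two bases. For a point $(x:y)$ of
$\PP^1$ over a discretely valued extension of $K$ put
\[
\mu(x:y)=\min(w(\ell_1),w(\ell_1'))-\min(w(\ell_2),w(\ell_2')).
\]
For a closed point $z\in X$ let $f_z$ be the residue degree of $K(z)/K$. Using
the normalized valuation of $K(z)$, define
\[
\chi(z)=\begin{cases}\mu(x(z):y(z))\bmod 2&\text{if $f_z$ is odd,}\\
0&\text{if $f_z$ is even.}\end{cases}
\]
We extend $\chi$ linearly to zero-cycles. Note that $\chi$ is locally constant
on $X(K)$.

\begin{prop}[Reciprocity]\label{Rec}
If both bases are normic, then $\chi$ induces a homomorphism
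$CH_0(X)\to\Z/2$.
\end{prop}

\begin{proof}
Let $\nu:D\to X$ be the normalization of an integral curve on $X$ and let
$h\in K(D)^\times$. We must show that $\chi(\nu_*\dv(h))=0$. If $x$ and $y$
vanish on $\nu(D)$, then every closed point of $\nu(D)$ has even residue degree
by the Assumption, and we are done. Otherwise $(x:y)$ extends to a morphism
$\phi:D\to\PP^1_K$.

For a closed point $z\in D$ let $\mu_z$ be the value of $\mu$ at $\phi(z)$,
computed with the normalized valuation of $K(z)$. Then
\begin{equation}\label{push}
\chi(\nu_*z)\equiv f_z\mu_z\pmod2 .
\end{equation}
Indeed, if $f_{\nu(z)}$ is even then both sides are even. If it is odd, the
formula holds because $[K(z):K(\nu(z))]$ is the product of the ramification
index and the residue degree.

Choose a regular projective flat model $\mathcal{D}$ of $D$ over $\OO$ on which
the maps $(\ell_i:\ell_i')$ extend to morphisms $g_i:\mathcal{D}\to\PP^1_\OO$,
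for $i=1,2$. For its existence, and for the intersection numbers below, see
\cite[\S\S8.3, 9.1, 9.2]{Liu}. All degrees are taken over $k$. The line bundles
$\mathcal{L}_i=g_i^*\OO(1)$ are both identified with $\phi^*\OO(1)$ on the generic
fibre. This identification defines a vertical divisor $Z$ with
$\OO(Z)\cong\mathcal{L}_2\otimes\mathcal{L}_1^{-1}$. Over the valuation ring of
$K(z)$, the bundle $\mathcal{L}_i$ is the lattice spanned by $\ell_i$ and
$\ell_i'$ in the fibre of $\phi^*\OO(1)$ at $z$. Therefore the closure $\bar z$
of $z$ satisfies
\begin{equation}\label{hor}
(Z\cdot\bar z)\equiv f_z\mu_z\pmod 2 .
\end{equation}
{\bf Claim.} For every component $Y$ of the special fibre of $\mathcal{D}$ the
degree of $\mathcal{L}_i|_Y$ is even.\\[2mm]
If $g_i$ contracts $Y$, the degree is zero. Otherwise $\ell_i/\ell_i'$ is a unit
at the generic point of $Y$, and the degree is that of the divisor of zeros of
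its residue class $\bar g\in k(Y)$. If $k'\subset k(Y)$, every place of $k(Y)$
has even degree. If not, $K(D)$ with the valuation of $Y$ is an odd extension of
$K$. As the basis is normic, $\bar g$ is a norm from $k(Y)\otimes_kk'$. A place
of odd degree is inert in this extension, so $\bar g$ has even order there. This
proves the claim.

Thus $(Z\cdot Y)$ is even for all $Y$. Since $Z$ is vertical, its intersection
number with the divisor of $h$ on $\mathcal{D}$ is zero. The vertical part of that
divisor contributes an even number, so
$\sum_z\ord_z(h)\,(Z\cdot\bar z)$ is even. Now \eqref{push} and \eqref{hor}
give $\chi(\nu_*\dv(h))=0$.
\end{proof}

\section{Non-vanishing}

\subsection{Two quadrics}\mbox{}\\
Give $\PP^5$ the coordinates $x,y,a=(a_1,a_2),b=(b_1,b_2)$. Let $P_x$ and $P_y$
be the points at which only $x$, respectively only $y$, is non-zero.

\begin{theo}[Non-vanishing]\label{NonVan}
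Let $Q_1,Q_2$ be quadratic forms over $\OO$ which vanish at $P_x$ and $P_y$ and
satisfy
\[
Q_1\equiv N(a)-xy\pmod{\pi},\qquad Q_2\equiv N(b)-\pi xy\pmod{\pi^2}.
\]
Let $X\subset\PP^5_K$ be their zero scheme. Then there is a homomorphism
$\chi:CH_0(X)\to\Z/2$, locally constant on $X(K)$, with $\chi(P_x)=0$ and
$\chi(P_y)=1$.
\end{theo}

\begin{proof}
Take a point of $X$ over an odd extension, and scale it so that the minimum of
the valuations of its coordinates is $0$. A bar denotes a residue class. The
equation $Q_2=0$ gives $N(\bar b)=0$, so $\bar b=0$. The equation $Q_1=0$ gives
\begin{equation}\label{first}
N(\bar a)=\bar x\bar y .
\end{equation}
If $\bar x=\bar y=0$, then $\bar a=0$ too, which is impossible. Hence
$\min(w(x),w(y))=0$, and the Assumption of Section~2 holds.

The basis $(x,y)$ is normic. Indeed, if $w(x)=w(y)$ then both are units, and
$\bar x/\bar y=N(\bar a/\bar y)$ by \eqref{first}.

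The basis $(x,\pi y)$ is normic as well. If $w(x)=w(\pi y)$, then $y$ is a unit
and $\bar x=0$, so $\bar a=0$ by \eqref{first}. Write
$Q_2=N(b)-\pi xy+\pi^2G$. The form $G$ has no term in $y^2$, because $Q_2$
vanishes at $P_y$. So $w(G)>0$ at our point. In the equation
\[
N\Big(\frac{b}{\pi y}\Big)=\frac{x}{\pi y}-\frac{G}{y^2}
\]
the right side is therefore a unit with the same residue class as $x/\pi y$. By
\eqref{normval} the pair $b/\pi y$ is integral, and this residue class is a value
of $N$.

Apply Proposition~\ref{Rec} to these two bases. We have $\mu(1:0)=0$ and
$\mu(0:1)=-1$.
\end{proof}

The smooth complete intersections form a non-empty Zariski open subset of the
space of pairs of forms vanishing at $P_x$ and $P_y$. So they are dense among the
pairs allowed in the theorem. Here is an explicit one.

\begin{lem}\label{Explicit}
If the characteristic of $K$ is not $2$, the forms
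\[
Q_1=N(a)-xy+\pi b_1^2,\qquad Q_2=N(b)-\pi xy+\pi^2(x+y)a_1
\]
satisfy the hypotheses of Theorem~\ref{NonVan} and define a smooth complete
intersection.
\end{lem}

\begin{proof}
The first assertion is clear. By \cite[Proposition 2.1]{Re}, smoothness means
that the determinant of the pencil has six distinct roots in $\PP^1$. Completing
the square, write $N(a)=\tilde a_2^2+ca_1^2$ and $N(b)=\tilde b_2^2+cb_1^2$. Here
$-4c$ is the discriminant of $\theta$, a unit, so $v(c)\le0$. Then
\[
tQ_1-Q_2=t\tilde a_2^2-\tilde b_2^2+(\pi t-c)b_1^2
+\big[\,cta_1^2-(t-\pi)xy-\pi^2(x+y)a_1\big].
\]
Up to a non-zero constant its determinant is
\[
t\,(\pi t-c)\,(t-\pi)\,\big(ct(t-\pi)+\pi^4\big).
\]
This has degree $5$, so $\infty$ is a simple root. The last factor has
discriminant $c\pi^2(c-4\pi^2)\neq0$. Its roots are integral and differ from $0$
and $\pi$, whereas $c/\pi$ is not integral. So the six roots are distinct.
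\end{proof}

\subsection{More quadrics}

\begin{theo}\label{Higher}
For every $s\ge2$ there is a smooth complete intersection $X$ of $s$ quadrics in
$\PP^{2s+1}_K$ and a homomorphism $A_0(X)\to(\Z/2)^{s-1}$ which is surjective on
the subgroup generated by differences of rational points.
\end{theo}

\begin{proof}
Choose distinct $e_1,\dots,e_s\in\OO$ and an integer $m$ with
$v(e_i-e_j)\le m-3$ for $i\ne j$. Put $\ell_j=x-e_jy$ and
$\ell_j'=\ell_j-\pi^my$. Use the coordinates $x,y$ and $s$ pairs
$a^{(1)},\dots,a^{(s)}$, and consider the forms
\[
Q_j^0=N(a^{(j)})-\ell_j\ell_j'\qquad(1\le j\le s).
\]
Let $X$ be defined by forms $Q_j\equiv Q_j^0\pmod{\pi^M}$, where $M>2m$.

Take a point of $X$ over an odd extension, scaled as before. If
$\bar x=\bar y=0$, then all $a^{(j)}$ reduce to zero, which is impossible. So
$\min(w(x),w(y))=0$, and hence $\min(w(\ell_j),w(\ell_j'))\le m\,w(\pi)$. If
$w(\ell_j)=w(\ell_j')$, it follows that $N(a^{(j)}/\ell_j')-\ell_j/\ell_j'$ has
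positive valuation. By \eqref{normval} each basis $(\ell_j,\ell_j')$ is normic.
For $2\le j\le s$ let $\chi_j:CH_0(X)\to\Z/2$ be the character which
Proposition~\ref{Rec} attaches to the $j$-th basis and the first one.

Let $y=1$, and let $x$ be $e_j+\pi^{m-1}$ or $e_j+\pi^{m-2}$. For every $i$ we
have $v(\ell_i)=v(\ell_i')<m$. So $\ell_i\ell_i'$ has even valuation and is a
norm from $K'$. This gives a common zero of the $Q_i^0$ with all $a^{(i)}\ne0$.
At this zero the Jacobian matrix with respect to the $a^{(i)}$ has rank $s$. By
the implicit function theorem, for $M$ large $X$ has rational points $P_j,P_j'$
with these two values of $(x,y)$. Passing from $P_j$ to $P_j'$ changes
$v(\ell_j)$ by one and leaves $v(\ell_i)$ unchanged for $i\neq j$. Hence
$\chi_i(P_j-P_j')=\delta_{ij}$ for $2\le i,j\le s$.

Finally we may take $X$ smooth of codimension $s$, since this is a non-empty
Zariski open condition on $(Q_1,\dots,Q_s)$.
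\end{proof}

\section{The Discriminant Curve}

\noindent From here to the end of Section~6, $K$ is a finite extension of $\Q_p$
and $X\subset\PP^5_K$ is an arbitrary smooth complete intersection
$Q_1=Q_2=0$ with a rational point. We first recall the quadric bundle of
\cite[\S3]{CSS}. In suitable coordinates
\[
Q_1=x_0x_1+q_1(x_1,\dots,x_5),\qquad Q_2=x_0x_2+q_2(x_1,\dots,x_5).
\]
For $(t_0:t_1)\in\PP^1$ consider the quaternary form
\[
(t_1q_1-t_0q_2)(t_0z,\,t_1z,\,x_3,\,x_4,\,x_5).
\]
These forms define a quadric surface bundle $\mathcal{Q}\to\PP^1_K$. Its open
subset $t_0z\ne0$ is isomorphic to the open subset $x_1\neq0$ of $X$. Locally on
$\PP^1$, the form $t_1Q_1-t_0Q_2$ is the orthogonal sum of a hyperbolic plane and
the quaternary form. Its determinant has simple zeros, so $\mathcal{Q}$ is simple.
As $A_0$ is a birational invariant of smooth projective varieties
\cite[Example 16.1.11]{Ful}, we have $A_0(X)\cong A_0(\mathcal{Q})$.

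Let $q$ be the form over $F=K(t)$ obtained by setting $(t_0,t_1)=(1,t)$, and let
$d$ be its determinant. At a finite closed point $q$ itself has the shape
\eqref{simple}, while at $\infty$ the form $t^{-1}q$ has this shape. The field
$E=F(\sqrt d)$ is the function field of the curve of genus two
\[
C:\quad y^2=-\det(tQ_1-Q_2).
\]
Let $\alpha\in H^2(E)$ be the Clifford class of $q$. Computing it from the subform
$\langle u_1,u_2,u_3\rangle$ of \eqref{simple} shows that it is unramified on
$C$. Fix a lift $\tilde\alpha\in H^2(C)$. For a subgroup $G\subset E^\times$ we
write $\alpha\cup G$ for the group of all $\alpha\cup(g)$ with $g\in G$.

\begin{prop}\label{Formula}
There is an isomorphism
\[
A_0(X)\cong\big(\Hnr(C)\cap(\alpha\cup E^\times)\big)\big/\,
(\alpha\cup K^\times).
\]
\end{prop}

\begin{proof}
By Propositions~\ref{RankFour}(ii) and~\ref{CSk} we have
$A_0(X)\cong(\alpha\cup F^\times_{\mathrm{dn}})/(\alpha\cup K^\times)$. So it is
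enough to prove the next two claims.\\[2mm]
{\bf Claim.} An element $f\in F^\times$ lies in $F^\times_{\mathrm{dn}}$ if and
only if $\alpha\cup(f)\in\Hnr(C)$.\\[2mm]
The condition is necessary because $\alpha$ is unramified. Conversely assume it,
and let $P\in\PP^1$ be a closed point. Since $N_q(F)$ contains the squares, we
may assume that $f$ has odd order at $P$. We must find an element of $N_q(F)$ of
odd order at $P$. For this it suffices that the form \eqref{simple}, which
represents a unit, also represents an element of order one. This is clear if
$\delta=1$. Let $\delta=0$, and let $P'\in C$ lie over $P$. Then $C\to\PP^1$ is
\'etale at $P'$, so the residue of $\alpha\cup(f)$ at $P'$ is $\alpha(P')$. Thus
$\alpha(P')=0$, and the reduction of \eqref{simple} is isotropic by
Proposition~\ref{RankFour}(i). As this reduction is non-degenerate, a suitable
lift of an isotropic vector has a value of order one.\\[2mm]
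{\bf Claim.} If $g\in E^\times$ and $\alpha\cup(g)$ is unramified, then
$\alpha\cup(g)\in\alpha\cup F^\times$.\\[2mm]
This is an application of the norm principle of Elman and Lam \cite{EL}, whose
argument we include. We may assume $\alpha\ne0$. Write $\alpha=(\alpha_0)_E$ and
let $\varphi$ be the norm form of $\alpha_0$ over $F$. The corestriction
$\alpha_0\cup(N_{E/F}\,g)$ is unramified on $\PP^1_K$, so it comes from
$H^3(K)=0$. Hence $\varphi\otimes\langle1,-N_{E/F}\,g\rangle$ is hyperbolic. Let
$\sigma:E\to F$ be a linear form with kernel $F$. The binary form
$u\mapsto\sigma(gu^2)$ has determinant $-N_{E/F}\,g$ up to squares. So the form
$u\mapsto\sigma(g\varphi(u))$ on $E^4$ is similar to the hyperbolic form above.
Thus $g\varphi(u)\in F$ for some $u\ne0$. Since $\varphi_E$ is anisotropic,
$f=g\varphi(u)$ is non-zero, and $\alpha\cup(f)=\alpha\cup(g)$.
\end{proof}

\begin{lem}\label{Constant}
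If $\alpha$ lies in the image of $H^2(K)$, then $\alpha=0$.
\end{lem}

\begin{proof}
Write $\alpha=(a)\cup(b)$ with $a,b\in K^\times$. By
Proposition~\ref{RankFour}(iii) there is $h\in F^\times$ with
$q\cong h\langle1,-a,-b,abd\rangle$. The divisor $\dv(h)+\infty$ has degree one.
So some closed point $P$ of odd degree occurs in it with odd multiplicity. At $P$
the form \eqref{simple} is then isometric over $F$ to
$h'\langle1,-a,-b,abd\rangle$, where $h'$ has odd order at $P$.

Compare the second residue forms in the Witt group of $K(P)$. If $\delta=1$, then
$d$ has odd order, and a multiple of $\langle1,-a,-b\rangle$ is Witt equivalent to
a form of rank one. If $\delta=0$, then $\langle1,-a,-b\rangle$ is a subform of a
hyperbolic form of rank four. In both cases $\langle1,-a,-b\rangle$ is isotropic
over $K(P)$. As $[K(P):K]$ is odd, $(a)\cup(b)=0$.
\end{proof}

\section{The Upper Bound}

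\noindent Propositions~\ref{Saito} and~\ref{Formula} show that $A_0(X)$ has order
at most $2^r$, where $r\le2$. In the case $r=2$ we gain a factor of two.

\begin{prop}\label{Bound}
If $r=2$ and $\alpha\cup K^\times=0$, then $\alpha=0$.
\end{prop}

\begin{proof}
{\bf Claim.} The curve $C$ has a divisor of degree one.\\[2mm]
The Jacobian has split toric reduction. So $C$ has a stable model over $\OO$
\cite[Theorem 2.4]{DM}, the dual graph of its geometric special fibre has first
Betti number $2$, and Frobenius acts trivially on the first homology of this
graph. The graph is a vertex with two loops, or two loops joined by an edge, or
two vertices joined by three edges. In the last two cases an automorphism which
exchanges the vertices acts non-trivially on the homology. Hence the components
of the special fibre are geometrically integral. They have smooth points over all
sufficiently large finite extensions of $k$, and these lift to points of $C$ over
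the corresponding unramified extensions of $K$. The claim follows.

In particular $\Pic(C)\cong\Z\oplus J(K)$, and $\Br(K)\to\Br(C)$ is injective.
Moreover $V\cap H^1(K)=0$, because $C$ has a closed point of odd degree. So $V$
embeds into the Galois invariants of the four-dimensional space
$M=H^1(C_{\bar K})\cong J[2]$. Put $h=\dim H^0(K,M)$. Put $e=[K:\Q_2]$ if $p=2$,
and $e=0$ otherwise. Local duality, Tate's Euler characteristic formula and
Mattuck's theorem \cite[I, \S\S2--3]{Mi} give
\[
\dim H^1(K)=2+e,\qquad \dim H^1(K,M)=2h+4e,\qquad \dim J(K)/2=h+2e .
\]
By the Hochschild--Serre spectral sequence $\dim H^2(C)\le2+2h+4e$.

Let $B\subset H^2(C)$ be spanned by the products $(a)\cup c$ with $a\in K^\times$
and $c\in V$. These vanish on $C_{\bar K}$, and the image of $B$ in $H^1(K,M)$ is
that of $H^1(K)\otimes V=H^1(K,V)$. The exact sequence
\[
0\lr V\lr H^0(K,M)\lr H^0(K,M/V)\lr H^1(K,V)\lr H^1(K,M)
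\]
shows that the kernel of the last map has dimension at most $4-h$. Therefore
\[
\dim B\ge2(2+e)-(4-h)=h+2e,\qquad \dim B^\perp\le2+h+2e ,
\]
where $B^\perp$ is the orthogonal of $B$ for the cup product on $H^2(C)$.

Now $B^\perp$ contains $\Pic(C)/2$, because the elements of $V$ vanish at all
closed points. It contains $H^2(K)$, because $H^3(K)=0$. The sum of these two
subspaces is direct and has dimension $2+h+2e$. Hence
\[
B^\perp=\Pic(C)/2\oplus H^2(K).
\]
By hypothesis and \eqref{loc}, each class $\tilde\alpha\cup(a)$ is a sum of Gysin
classes, and so is orthogonal to $V$. This means $\tilde\alpha\in B^\perp$. Thus
$\alpha$ comes from $H^2(K)$, and $\alpha=0$ by Lemma~\ref{Constant}.
\end{proof}

\section{Local Conditions}

\noindent In this section $p$ is odd. Let $\mathcal{C}$ be a regular projective
model of $C$ over $\OO$ whose reduced special fibre has strict normal crossings.
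For a component $Y$ of the special fibre let
$\partial_Y:H^i(E)\to H^{i-1}(k(Y))$ be the residue map. Set
\[
\Xi=\{\xi\in\Hnr(C)\mid
\partial_Y\xi\in\partial_Y(\alpha\cup E^\times)\text{ for all }Y\}.
\]

\begin{prop}\label{LocGlob}
We have $\Hnr(C)\cap(\alpha\cup E^\times)=\Xi$.
\end{prop}

\begin{proof}
One inclusion is clear. Let $\xi\in\Xi$ be non-zero, and lift it to
$\tilde\xi\in H^3(C)$.\\[2mm]
{\bf Claim.} For every discrete valuation $w$ of $E$, the image of $\xi$ over the
completion $E_w$ lies in $\alpha\cup E_w^\times$.\\[2mm]
The group $\OO^\times$ is the product of a finite group and a $2$-divisible group,
so $w$ vanishes on it. As $1+\pi\in\OO^\times$, we get $w(\pi)\ge0$. Hence $w$ has
a centre on $\mathcal{C}$. If the centre is a closed point $P$ of $C$, then $\xi$
is unramified at $w$ and vanishes over $E_w$, since $H^3(K(P))=0$. Suppose it is
the generic point of a component $Y$. Choose $g_Y\in E^\times$ with
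$\partial_Y\xi=\partial_Y(\alpha\cup(g_Y))$. As $H^3(k(Y))=0$, we have
$\xi=\alpha\cup(g_Y)$ over the henselization of $E$ at $Y$.

It remains to treat a centre $P$ which is a closed point of the special fibre.
Let $R$ be the henselian local ring at $P$. Choose regular parameters $s_1,s_2$
on $\mathcal{C}$ at $P$ such that $s_1=0$ defines a component $Y$ and $s_1s_2$
vanishes on the special fibre. The morphism $\Spec(E_w)\to C$ factors through
$U=\Spec(R[1/s_1s_2])$. By absolute purity \cite{Fuj}, $H^*(U)$ is a free module
over $H^*(k(P))$ with basis $1$, $(s_1)$, $(s_2)$, $(s_1)\cup(s_2)$. So $H^3(U)$
has a single non-zero element
\[
\omega=(u)\cup(s_1)\cup(s_2),
\]
where $u\in R^\times$ is a non-square. Every non-zero element of $H^2(U)$ has
product $\omega$ with one of $(u)$, $(s_1)$, $(s_2)$. It therefore suffices to
show that $\tilde\xi|_U=\omega$ implies $\tilde\alpha|_U\ne0$. Let $L$ be the
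fraction field of the henselization of $R$ at the prime $(s_1)$. Over $L$ we have
$\xi=\alpha\cup(g_Y)$, and $\omega\ne0$, as one sees by taking two residues. So
$\alpha\ne0$ over $L$. This proves the claim.

Let $\varphi$ be the norm form of $\alpha$. By Proposition~\ref{Hasse}(i), $\xi$
is the symbol of an anisotropic $3$-fold Pfister form $\psi$. By the claim and
Proposition~\ref{Pfister}(ii), $\varphi$ is a subform of $\psi$ over every $E_w$.
Let $\rho$ be the anisotropic part of $\psi\perp-\varphi$ over $E$. If $\rho$ had
rank greater than $4$, it would be isotropic over every $E_w$, contrary to
Proposition~\ref{Hasse}(ii). Hence $\psi\cong\varphi\perp\rho$. Now
Proposition~\ref{Pfister}(iii) gives $\xi\in\alpha\cup E^\times$.
\end{proof}

\begin{rem}\label{Test}
Membership in $\Xi$ is a finite test. By Kato \cite{Ka}, $\Hnr(C)$ is the group of
cycles modulo $2$ in the dual graph of the special fibre. The class
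$\partial_Y\xi$ has non-zero local invariant exactly at the points of $Y$ which
are edges of $\xi$. Let $\varpi_Y$ be a uniformizer at $Y$, and put
$(a_Y)=\partial_Y\alpha$ and $\beta_Y=\partial_Y(\alpha\cup(\varpi_Y))$. The group
$\partial_Y(\alpha\cup E^\times)$ is generated by $\beta_Y$ and the classes of
order dividing $2$ split by $k(Y)(\sqrt{a_Y})$. So the condition at $Y$ says that
one of $\partial_Y\xi$ and $\partial_Y\xi-\beta_Y$ has invariant zero at all
places of $k(Y)$ where $a_Y$ is a square.
\end{rem}

\section{Main theorems}

\begin{theo}\label{Main}
Let $K$ be a finite extension of $\Q_p$.\\
(i) For every smooth complete intersection of two quadrics $X\subset\PP^5_K$ with
a rational point, $A_0(X)$ has order at most $2$.\\
(ii) If $X$ is a smooth complete intersection as in Theorem~\ref{NonVan}, for
example that of Lemma~\ref{Explicit}, then $A_0(X)=\Z/2$, generated by $P_x-P_y$.
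The points $P_x$ and $P_y$ are not $R$-equivalent.
\end{theo}

\begin{theo}\label{Main2}
Let $X$ be as in Theorem~\ref{Main}(i) and let $p$ be odd. Then
\[
A_0(X)\cong\Xi/(\alpha\cup K^\times).
\]
\end{theo}

\begin{proof}[Proof of Theorem~\ref{Main}]
We use Proposition~\ref{Formula}. If $\alpha=0$, then $A_0(X)=0$. If $r\le1$,
then $\Hnr(C)$ has order at most $2$. If $\alpha\neq0$ and $r=2$, then $\Hnr(C)$
has order $4$ and $\alpha\cup K^\times\neq0$ by Proposition~\ref{Bound}. This
proves (i). Part (ii) follows from (i) and Theorem~\ref{NonVan}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main2}]
Combine Propositions~\ref{Formula} and~\ref{LocGlob}.
\end{proof}

Over a number field there is no uniform bound.

\begin{coro}
Let $L$ be a number field and let $m\ge1$. There is a smooth complete
intersection of two quadrics $X\subset\PP^5_L$ with $2^m$ rational points, no two
of which are rationally equivalent.
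\end{coro}

\begin{proof}
Let $S$ be a set of $m$ finite places of $L$. Choose forms $Q_1,Q_2$ over $L$
which vanish at $P_x$ and $P_y$ and are close, at each $v\in S$, to the forms of
Lemma~\ref{Explicit} for $L_v$. Then $X$ is smooth. Theorem~\ref{NonVan} gives
characters $\chi_v$ of $CH_0(X_{L_v})$ which are locally constant and take both
values on $X(L_v)$. As $X$ has a rational point, it satisfies weak approximation
\cite[Theorem 3.11]{CSS}. So the map $(\chi_v):X(L)\to(\Z/2)^S$ is surjective.
\end{proof}

\section{Comparison with the Brauer--Manin pairing}

\noindent For a smooth projective variety $X$ of dimension $n$ over a $p$-adic
field $K$, evaluation of Brauer classes defines a pairing
$CH_0(X)\times\Br(X)\to\Q/\Z$. Parimala and Suresh \cite{PS1} showed that this
pairing can miss zero-cycles on a conic bundle over a curve. The same happens on
Fano complete intersections.

\begin{theo}
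For every $p$-adic field $K$ and every $n\ge3$ there is a smooth Fano complete
intersection $X$ of dimension $n$ over $K$ with the following properties. The
group $A_0(X)$ is orthogonal to $\Br(X)$, and the kernel of the cycle class map
\[
CH_0(X)/2\lr H^{2n}(X)
\]
has dimension at least $n-2$.
\end{theo}

\begin{proof}
Take $X$ from Theorem~\ref{Higher} with $s=n-1$. Its anticanonical bundle is
$\OO(2)$. The map $\Br(K)\to\Br(X)$ is surjective for a smooth complete
intersection of dimension at least three \cite[Appendix A]{PV}, so $A_0(X)$ is
orthogonal to $\Br(X)$. The group $H^{2n}(X)$ is dual to $H^2(X)$, and the
pairing of a zero-cycle with $H^2(X)$ factors through $\Br(X)$. Hence $A_0(X)$
has trivial image in $H^{2n}(X)$. Since $X$ has a rational point, $A_0(X)/2$
embeds into $CH_0(X)/2$. It has dimension at least $n-2$ by
Theorem~\ref{Higher}.
\end{proof}

\end{document}
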